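\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\ii}{\mathrm i}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Semiclassical multiple orthogonal polynomials]
{Strong asymptotics for semiclassical multiple orthogonal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain strong asymptotics for multiple orthogonal polynomials of types I and II for any number of weights $e^{-nV_k}$ with polynomial $V_k$, and for the diagonal Hermite--Pad\'e polynomials of any Fuchsian system. The result has the form conjectured by Nuttall and needs no genericity assumption. When the spectral curve is regular we express the leading term by theta functions. This applies to random matrices with external source, for general polynomial potentials and any number of source eigenvalues.
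\end{abstract}

\maketitle

\section{Multiple orthogonal polynomials of large degree}

The average characteristic polynomial of the Hermitian ensemble with external source
\begin{equation}\label{model}
\frac1Z\, e^{-n\Tr(V(M)-AM)}\,dM
\end{equation}
is a multiple orthogonal polynomial for the weights $e^{-n(V(x)-a_kx)}$, where $a_1,\dots,a_m$ are the distinct eigenvalues of $A$, see \cite{BK1}. In the Hermite and Laguerre cases, Bleher and Kuijlaars \cite{BK} wrote the polynomials of both types as contour integrals. Steepest descent then gives a sum of at most $m+1$ exponentials, one for each saddle point. No such integral is known for a general potential. We show that the asymptotic formula survives, for two families of polynomials.

The first family has \emph{exponential weights}. Let $V_1,\dots,V_m$ be non-constant real polynomials with positive leading coefficients, no two of which differ by a constant. Put $w_k(x)=x^pe^{-nV_k(x)}$ on $\Sigma$. Here either $\Sigma=\R$, $p=0$ and all degrees are even, or $\Sigma=(0,\infty)$ and $p\ge0$ is an integer. Fix positive integers $d_1,\dots,d_m$ and let $\vec n=n\vec d+O(1)$. A type II polynomial is any $P\not\equiv0$ of degree at most $|\vec n|=n_1+\dots+n_m$ with
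\[
\int_\Sigma P(x)x^jw_k(x)\,dx=0,\qquad j<n_k,\quad k=1,\dots,m.
\]
Type I polynomials $A_1,\dots,A_m$ are not all zero, have $\deg A_k<n_k$, and are such that $Q=\sum A_kw_k$ is orthogonal to $x^j$ for $j\le|\vec n|-2$.

The second family comes from \emph{Fuchsian systems}. Let $f=(f_0,\dots,f_m)$ be holomorphic at infinity, with $f_0(\infty)\neq0$ and with components linearly independent over $\C(z)$. Assume that $f'=\mathcal Af$, where $\mathcal A$ is a rational matrix and all singular points of the system are regular. The Hermite--Pad\'e polynomials of types I and II are any non-zero vectors $\mathbf A$, $\mathbf P$ with
\begin{align*}
\deg A_k&\le n,& A_0f_0+\dots+A_mf_m&=O(z^{-m(n+1)}),\\
\deg P_k&\le mn,& P_0f_k-P_kf_0&=O(z^{-n-1}).
\end{align*}
They are multiple orthogonal for the weights $f_k/f_0$ on a large circle. Examples are products $f_k=\prod_j(z-z_j)^{\alpha_{jk}}$, polylogarithms, and Cauchy transforms of Jacobi weights.

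For $m=1$ there is a general theory, see \cite{DKMVZ} for exponential weights and \cite{St,AY} for Pad\'e approximants. For $m\ge2$, Nuttall \cite{N} conjectured that Hermite--Pad\'e polynomials are asymptotic to solutions of a scalar boundary value problem on some Riemann surface with $m+1$ sheets. In general the surface is not known. The conjecture has been studied when the $f_k$ are meromorphic on such a surface \cite{N,KPSC}, and for special configurations \cite{AKV,R,KLS}. For the products above, \cite{MRS} lists strong asymptotics as open even in the simplest cases. For the model \eqref{model} with non-quadratic $V$ and fixed $m\geq 2$, the steepest descent analysis has been done for even potentials and two eigenvalues $\pm a$ of equal multiplicity \cite{ALT,BDK}. For general $V$ and $m=2$, the paper \cite{MS} describes subsequential limits of the zero distribution, assuming that the zeros stay bounded.

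Our main result is Theorem \ref{main}. It says that, away from a finite set and up to an elementary factor, each of our polynomials is locally of the form
\begin{equation}\label{form}
\sum_{i=0}^m c_i(z)\,e^{nG_i(z)}\bigl(\Psi_{n,i}(z)+o(1)\bigr).
\end{equation}
The $G_i$ are the branches of an Abelian integral on a surface $\cR$ with $m+1$ sheets, and the $c_i$ do not depend on $n$. The function $e^{nG}\Psi_n$ solves a scalar boundary value problem on $\cR$ whose solution space has bounded dimension. The formula holds along the full sequence, and also on the curves where the zeros accumulate. We assume neither normality of the indices nor anything about $\cR$. In Section \ref{theta} we compute $\Psi_n$ when $\cR$ is regular. We do not compute it in the degenerate cases, and we do not treat vectors $f$ that satisfy no system of size $m+1$.

Sections \ref{gauges} and \ref{curve} construct $\cR$. The objects used there are in effect harmonic maps to a building, as in \cite{GS,KNPS}, and the passage to a line bundle on $\cR$ is the abelianization of \cite{GMN}. No results from these papers are needed. In Section \ref{strong}, one growth estimate replaces all the local parametrices of a Riemann--Hilbert analysis.

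\section{Subharmonic gauges}\label{gauges}

Let $W$ be a vector space of dimension $r$ over a countable field $\K$. A \emph{gauge} is a function $\alpha:W\to[-\infty,\infty)$ with
\[
\alpha(0)=-\infty,\qquad \alpha(cv)=\alpha(v)\ \ (c\ne0),\qquad \alpha(v+w)\le\max(\alpha(v),\alpha(w)).
\]
Its sublevel sets form a flag of subspaces. A basis is \emph{adapted} if $\alpha(\sum c_iv_i)=\max_{c_i\ne0}\alpha(v_i)$. Any two flags are spanned by a common basis, so any two gauges have a common adapted basis.

The values $\alpha^1\le\dots\le\alpha^r$ on an adapted basis are the \emph{exponents}. The exponents of a restriction to a subspace form a sublist of them. The ordered values on any basis dominate the exponents, so
\begin{equation}\label{det}
D(\alpha):=\sum_i\alpha^i=\min_{\text{bases}}\sum_i\alpha(v_i).
\end{equation}
If $D(\alpha)$ is finite and a basis exceeds this minimum by at most $C$, then exchanging one vector shows that
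\begin{equation}\label{exchange}
\alpha\Bigl(\sum c_iv_i\Bigr)\ge\alpha(v_j)-C\qquad\text{whenever }c_j\ne0.
\end{equation}
In particular, a minimizing basis is adapted.

A \emph{subharmonic gauge} on a plane domain is a family of gauges $\psi_z$ such that $\psi(v):z\mapsto\psi_z(v)$ is subharmonic, and not identically $-\infty$, for each $v\ne0$. Since $W$ is countable, $D(\psi)$ is finite almost everywhere.

\subsection{The sum of the exponents}
For $r=2$ the next statement is essentially a lemma of Eremenko and Sodin \cite{ES}. The proof uses the sup-convolution from the theory of viscosity solutions.

\begin{lemma}\label{key}
If $\psi$ is a subharmonic gauge, then $D(\psi)$ is subharmonic.
\end{lemma}

\begin{proof}
We work on a disc on which $\psi$ is bounded above. By \eqref{det}, $D$ commutes with decreasing limits. Replacing $\psi(v)$ by $\max(\psi(v),-L)$ for $v\neq0$, we may assume that $\psi$ is bounded. The gauges
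\[
\psi^\epsilon_z(v)=\sup_w\bigl(\psi_w(v)-|z-w|^2/\epsilon\bigr)
\]
decrease to $\psi$ as $\epsilon\downarrow0$. On a smaller disc and for small $\epsilon$, the function $\psi^\epsilon(v)$ is a continuous supremum of subharmonic functions, hence subharmonic. Moreover $\psi^\epsilon(v)+|z|^2/\epsilon$ is convex. So it suffices to treat $\psi=\psi^\epsilon$.

Take a basis adapted to both $\psi_{z+h}$ and $\psi_{z-h}$, and use it in \eqref{det} at $z$. This gives
\[
2D(\psi_z)\le D(\psi_{z+h})+D(\psi_{z-h})+2r|h|^2/\epsilon .
\]
Hence the bounded function $D(\psi)+r|z|^2/\epsilon$ is convex. The singular part of $\Delta D(\psi)$ is therefore non-negative. By Alexandrov's theorem, the density of the absolutely continuous part is the trace of the pointwise Hessian.

The disc is covered by countably many sets, on each of which $D(\psi)=\sum\psi(v_i)$ for a fixed basis. At almost every point of such a set the two sides have the same Hessian. The Hessian of the right-hand side has non-negative trace.
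\end{proof}

\subsection{Harmonic gauges}
We call a subharmonic gauge \emph{harmonic} if $D(\psi)$ is harmonic. Its exponents are locally bounded above, and therefore also locally bounded below. We write $\partial=\partial/\partial z$.

\begin{proposition}\label{reg}
Let $\psi$ be a harmonic gauge.
\begin{itemize}
\item[(a)] If $|\psi^i|\le M$ for all $i$ on a disc of radius $\rho$, then all $\psi(v)$, $v\ne0$, have Lipschitz constant at most $C_rM/\rho$ on the concentric disc of radius $\rho/8$.
\item[(b)] The coefficients of the polynomial $\prod_i(\xi-2\partial\psi^i)$ agree almost everywhere with holomorphic functions.
\item[(c)] Outside the discrete set where the number of distinct roots of this polynomial drops, the unordered exponents are locally the values of $r$ harmonic functions.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\chi$ be a second harmonic gauge, and put $\lambda_i=\chi(v_i)-\psi(v_i)$ in a common adapted basis. Then $\sum\lambda_i$ is harmonic, and by Lemma \ref{key}
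\begin{equation}\label{relative}
\sum_i(\lambda_i-c)_+=D\bigl(\max(\psi,\chi-c)\bigr)-D(\psi)
\end{equation}
is subharmonic for every real $c$. We also use two standard facts. A bounded function with non-negative Laplacian is in $W^{1,1}_{\rm loc}$, with a norm controlled by its bound. Two Sobolev functions have the same gradient almost everywhere on the set where they agree.

(a) Let $\rho=1$. The sum of the $k$ largest exponents is the supremum of $D(\psi|_{W'})$ over the countably many subspaces $W'$ of dimension $k$. So it agrees almost everywhere with a bounded subharmonic function. Hence $\Gamma=\sum|\nabla\psi^i|$ has $L^1$ norm at most $CM$ on the disc of radius $3/4$. At each point $\psi(v)$ equals an exponent, so $|\nabla\psi(v)|\le\Gamma$ almost everywhere.

Take $\chi_z=\psi_{z+h}$ with $|h|<1/4$. Then $|\lambda_i(z)|\le|h|\int_0^1\Gamma(z+sh)\,ds$ for almost every $z$. The function $\sum|\lambda_i|$ is subharmonic by \eqref{relative}, so it is at most $CM|h|$ on the disc of radius $1/4$. Since $|\chi(v)-\psi(v)|\le\max|\lambda_i|$, part (a) follows.

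(b) Fix $s\in\R$ and $h\in\C$, and put $\ell_i=s\psi^i+\nabla\psi^i\cdot h$. We apply \eqref{relative} to $\chi_z=(1+\epsilon s)\psi_{z+\epsilon h}$, with $\epsilon c$ in place of $c$. Almost every $z$ is a point of differentiability of the exponents, and a density point of a set on which $\psi(v_i)=\psi^i$ for a fixed ordered basis. By (a), we may replace $z+\epsilon h$ by a point of that set at the cost of an error $o(\epsilon)$. So \eqref{relative}, divided by $\epsilon$, converges boundedly almost everywhere to $\sum(\ell_i-c)_+$.

This limit has non-negative Laplacian, and $\sum\ell_i$ is harmonic. Integrating in $c$, we see that $\sum\phi(\ell_i)$ has non-negative Laplacian for every smooth convex $\phi$. On a bounded interval $x^k$ is a difference of convex functions, and powers of linear forms span all polynomials. Therefore
\begin{equation}\label{sobolev}
\sum_i\Pi(\psi^i,\nabla\psi^i)\in W^{1,1}_{\rm loc}\qquad\text{for every polynomial }\Pi.
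\end{equation}

Put $p_i=2\partial\psi^i$. We show by induction on $r$ that $s_k=\sum p_i^k$ is holomorphic, the case $r=1$ being trivial. Subtracting $D(\psi)/r$, we assume $D(\psi)=0$. Let $Z$ be the closed set on which all exponents vanish.

Near a point outside $Z$, some constant $c$ separates the exponents into two groups. By (a) the subspace $W'=\{\psi<c\}$ is locally constant. If $W''$ is a complement, then the exponents of $\psi|_{W'}$ and $\psi|_{W''}$ together are those of $\psi$. By Lemma \ref{key} both restrictions are harmonic. So $s_k$ is holomorphic outside $Z$. Almost everywhere on $Z$ we have $s_k=0$, and hence $\bar\partial s_k=0$ by \eqref{sobolev}. Weyl's lemma gives (b).

(c) Locally the distinct roots are holomorphic functions $\xi_j=2\partial h_j$ with $h_j$ harmonic. By \eqref{sobolev} and Lagrange interpolation, the function $\sum_{i:\,p_i=\xi_j}(\psi^i-h_j)^k$ is in $W^{1,1}_{\rm loc}$. Its gradient vanishes almost everywhere, so it is constant for each $k$. Hence the exponents are the $h_j$ plus constants, almost everywhere and then by continuity everywhere.
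\end{proof}

\section{The spectral curve}\label{curve}

\subsection{A common form of the problems}
Each of our problems comes with the following objects:
\begin{itemize}
\item a finite set $E$, and a local system $\cW$ on $\C\setminus E$ of vector spaces of dimension $m+1$ over a countable field $\K\subset\C$;
\item bases $b_0^\pm,\dots,b_m^\pm$ of $\cW$ over $\Omega^\pm=\{|z|\ge R,\ \pm\Im z\ge0\}$;
\item functions $\varphi_i=\Re V_i+\kappa_i\log|z|$, with polynomials $V_i$ and integers $\kappa_i$.
\end{itemize}
The $\kappa_i$ add up to zero, but no proper non-empty subset of them does. The polynomials of index $n$ define a non-zero linear map $y_n$ from local sections of $\cW$ to holomorphic functions.

For \emph{type II exponential weights} we take $\K=\mathbb Q$, with $E=\emptyset$ if $\Sigma=\R$ and $E=\{0\}$ otherwise. The system has bases $b_0,b_1^\pm,\dots,b_m^\pm$ on the two half-planes. They are glued by $b_k^+=b_k^-+b_0$ across $\Sigma$, and by the identity across the rest of the real line. We put $V_0=0$, $\kappa_0=|\vec d|$, $\kappa_k=-d_k$, and
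\[
y_n(b_0)=z^pP(z),\qquad y_n(b_k^\pm)=\frac{e^{nV_k(z)}}{2\pi\ii}\int_\Sigma\frac{P(x)w_k(x)}{x-z}\,dx .
\]

For \emph{type I Hermite--Pad\'e polynomials}, $E$ is the set of finite poles of $\mathcal A$. The branches of $f$ span the space of solutions, because a proper monodromy invariant space of solutions is annihilated by a non-zero rational covector. We complete $b_0^\pm=f$ to bases by other branches. We let $\K$ be generated by the coordinates of all branches in such a basis, and $\cW$ be the $\K$-span of the branches. We put $V_i=0$, $\kappa_0=-m$, $\kappa_k=1$, and $y_n(v)=\mathbf A\cdot v$.

In both cases there is a constant $N_0$, independent of $n$, such that
\begin{equation}\label{apriori}
\begin{aligned}
y_n(v)&=O(|z-z_0|^{-N_0})&&\text{in sectors at }z_0\in E,\\
y_n(b_i^\pm)&=O(|z|^{N_0}e^{n\varphi_i})&&\text{in }\Omega^\pm.
\end{aligned}
\end{equation}
The implied constants may depend on $n$.

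The two remaining problems are the \emph{dual} ones. They satisfy \eqref{apriori} for the dual system $\cW^*$, the dual bases, and the functions $-\varphi_i$. For type I exponential weights we put
\[
y_n(b_k^{\pm*})=A_kw_k,\qquad y_n(b_0^{\pm*})=-\frac1{2\pi\ii}\int_\Sigma\frac{Q(x)}{x-z}\,dx.
\]
For type II Hermite--Pad\'e polynomials we put $y_n(w)=w\cdot\mathbf P$, where $w$ solves the adjoint system. If $w\cdot f=0$ this equals $w\cdot(\mathbf P-P_0f/f_0)$, which gives \eqref{apriori}.

\subsection{The Riemann surface}
Gauges on $\cW$ are defined locally, as in Section \ref{gauges}. Their exponents are single-valued on $\C\setminus E$.

\begin{theorem}\label{surface}
There are a harmonic gauge $\psi$ on $\cW$, a connected compact Riemann surface $z:\cR\to\overline\C$ with $m+1$ sheets, and a function $u$ on $\cR$, harmonic except over infinity, with the following properties.
\begin{itemize}
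\item[(a)] The exponents of $\psi_z$ are the values of $u$ over $z$.
\item[(b)] The function $\xi=2\partial u$ is meromorphic on $\cR$ and has $m+1$ distinct branches. The differential $dG=\xi\,dz$ has imaginary periods and integer residues.
\item[(c)] We have $D(\psi)=\sum\varphi_i+{\rm const}$, and $\psi(b_i^\pm)=\varphi_i+O(1)$ in $\Omega^\pm$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1: a limit.} For exponential weights, normalize $\max_{|z|=1}|P|=1$. By orthogonality, the Cauchy integral of $Pw_k$ equals $z^{-n_k}$ times that of $x^{n_k}Pw_k$. So it is bounded by $e^{Cn}\min(1,|z|^{-n_k})/|\Im z|$. For Fuchsian systems, normalize $\max_k\max_{|z|=R}|A_k|=1$. The Schwarz lemma gives $|A_k|\le|z/R|^n$ and $|\mathbf A\cdot f|\le C|R/z|^{mn}$ for $|z|\ge R$.

In both cases the functions $\frac1n\log|y_n(v)|$ are locally uniformly bounded above. Near the real line we use the sub-mean value inequality to see this. Along a diagonal subsequence, each of them converges in $L^1_{\rm loc}$ to a subharmonic function $\psi(v)$, or locally uniformly to $\psi(v)\equiv-\infty$, see \cite[Section 3.2]{H}.

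An inequality between subharmonic functions that holds almost everywhere holds everywhere. So each $\psi_z$ is a gauge. Its exponents are bounded above near $E$, and $\psi(b_i^\pm)\le\varphi_i+C$ in the interior of $\Omega^\pm$.

\emph{Step 2: the limit is not degenerate.} The sections with $\psi(v)\equiv-\infty$ form a local subsystem $\cW_0$, which is proper by our normalization. Then $\psi$ induces a subharmonic gauge $\bar\psi$ on $\cW/\cW_0$. By Lemma \ref{key}, $D(\bar\psi)$ is subharmonic, and it extends across $E$. So its circular means cannot tend to $-\infty$. Suppose that $\cW_0\neq0$.

In the Fuchsian case $f\notin\cW_0$, since the branches of $f$ span $\cW$. So the quotient has a basis made of $f$ and at most $m-1$ of the $b_k^\pm$. This gives $D(\bar\psi)\le-\log|z|+C$, a contradiction.

In the exponential case $b_0\notin\cW_0$, and the images of $b_1^\pm,\dots,b_m^\pm$ modulo $\cW_0+\mathbb Qb_0$ are linearly dependent. Suppose that none of these images is zero. Then they contain two bases, indexed by sets $I$ and $I\cup\{k\}\setminus\{l\}$, and
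\[
D(\bar\psi)\le\Re\sum_{i\in I}V_i+\min\bigl(0,\Re(V_k-V_l)\bigr)+O(\log|z|).
\]
The circular means of the right-hand side tend to $-\infty$, a contradiction.

So $b_k^\pm\equiv c^\pm b_0$ modulo $\cW_0$ for some $k$, and $c^+-c^-=1$. Hence $\psi(b_0)\le\varphi_k+C$ in one of $\Omega^\pm$. Each of these contains a sector where $\Re V_k\le-c|z|$. Then the circular means of $\psi(b_0)$ tend to $-\infty$, which is again impossible. Thus $\cW_0=0$.

\emph{Step 3: the surface.} The subharmonic function $D(\psi)-\Re\sum V_i$ is bounded above, hence constant. So $\psi$ is harmonic, and (c) follows from \eqref{det} and continuity. The exponents are bounded near $E$. For large $z$ they are the numbers $\varphi_i(z)+O(1)$ in some order. By Proposition \ref{reg}(a), the polynomial of Proposition \ref{reg}(b) has rational coefficients.

Outside a finite set, the distinct harmonic germs of Proposition \ref{reg}(c) form a finite covering. Take a connected component with $l$ sheets, and let $H$ be the sum of its germs. Then $H$ extends to a harmonic function of polynomial growth on $\C$, so it is a polynomial. For some set $I$ of $l$ indices, $H(x)-\sum_{i\in I}\varphi_i(x)$ is bounded along a sequence $x\to+\infty$. This forces $\sum_{i\in I}\kappa_i=0$, so $l=m+1$.

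The covering is thus connected, with $m+1$ sheets. Two germs cannot differ by a non-zero constant, since repeated continuation would then produce infinitely many germs. We let $\cR$ be the compactification and $u$ the function defined by the germs. It is bounded near the finite punctures, hence harmonic there. At infinity each branch of $G$ is a Puiseux series plus $\kappa\log z$. Comparison along the positive axis shows that $\kappa$ is one of the $\kappa_i$. This gives (b).
\end{proof}

\subsection{Charts}
Let $T$ be the finite set made of $E$ and the points over which $\xi$ takes fewer than $m+1$ values. Let $S$ be the set of points outside $T$ where two branches of $u$ agree. Apart from a discrete subset $S_0$, the set $S$ is locally a single analytic arc.

A \emph{chart} is a simply connected domain in $\C\setminus T$, together with branches $G_0,\dots,G_m$ of $G$ on its $m+1$ sheets, and a basis $v_0,\dots,v_m$ of $\cW$ such that
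\[
\psi(v_i)=u_i=\Re G_i.
\]
Such a basis is adapted at every point of the chart.

\begin{lemma}\label{path}
Let $\gamma$ be a path that avoids $T\cup S_0$, has its ends outside $S$, and crosses $S$ transversally finitely often. Divide the branches of $u$ along $\gamma$ into numbered classes. Assume that, whenever branches from different classes meet, the one in the higher class has the larger derivative along $\gamma$.

Then the class of the branch $\psi(v)$ is non-decreasing along $\gamma$, for every $v\neq0$. It is constant for each vector of a basis that is adapted at both ends, and for each non-zero combination of such basis vectors of one class.
\end{lemma}

\begin{proof}
By continuity, $\psi(v)$ can pass from a branch $u_i$ to another branch $u_j$ only across an arc on which they agree. By subharmonicity, $u_j-u_i$ increases in the direction of crossing. This is the first claim.

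At either end, the values on an adapted basis run through all branches. So the sum of their classes does not change, and each class is constant. A combination of basis vectors of one class has that class at both ends.
\end{proof}

Near $z_0\in T\cup\{\infty\}$ we use the coordinate $t=z-z_0$ or $t=1/z$.

\begin{proposition}\label{charts}
\begin{itemize}
\item[(a)] Let $z_0\in\C\setminus E$, and group the sheets by the value of $(u,\xi)$ at $z_0$. Near $z_0$ the system $\cW$ is a direct sum of subspaces, one for each group, and the exponents of $\psi$ on each subspace are the branches in its group. In particular, every point outside $T$ lies in a chart.
\item[(b)] A punctured neighborhood of each $z_0\in T\cup\{\infty\}$ is covered by finitely many sectors that are charts, of which only consecutive ones overlap. If $u_j<u_i$ on an overlap, then
\[
\sup_{\arg t}\Bigl|t\frac{d}{dt}e^{-n(G_i-G_j)}\Bigr|,
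\]
taken over the overlap, is bounded and integrable with respect to $d|t|/|t|$, uniformly in $n\geq1$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Choose a direction $e$ such that $\Re(e\xi)$ separates the distinct values of $\xi$ over $z_0$. Number the groups so that $\Re(e\xi)$ is non-decreasing. Groups with the same $\xi$ do not meet near $z_0$. We can choose $e$ and a small $\epsilon$ so that $z_\pm=z_0\pm\epsilon e\notin S$.

For almost every $z$ close to $z_0$, Lemma \ref{path} applies to the broken line from $z_-$ through $z$ to $z_+$. Take a basis adapted at both $z_\pm$, and form the span of its vectors of one class. On this span $\psi_z$ takes only values of that class. Outside $S$ the exponents are simple, so by counting dimensions all values of the class occur. The claim follows by continuity.

(b) Each difference $G_i-G_j$ is a non-constant sum of a Puiseux series and a real multiple of $\log t$. There are three possibilities:
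\begin{enumerate}
\item $u_i-u_j=\Re(ct^\rho)+o(|t|^\rho)$ and $t(G_i-G_j)'\sim\rho ct^\rho$, with $c\rho\ne0$;
\item $u_i-u_j\sim\kappa\log|t|$ with $\kappa\ne0$, and $t(G_i-G_j)'=O(1)$;
\item $u_i-u_j$ has a non-zero limit, and $t(G_i-G_j)'=O(|t|^\epsilon)$.
\end{enumerate}
Call a direction singular if $\Re(ct^\rho)=0$ for some pair of the first kind. Take narrow sectors, each with at most one singular direction, so that the closed overlaps contain none. For small $|t|$, each $u_i-u_j$ then has either no zero or a non-vanishing angular derivative in a given sector.

No branches meet on the two boundary rays, so one basis is adapted along both. Apply Lemma \ref{path} to the circular arcs joining these rays, with one branch in each class, numbered by decreasing initial value. All but countably many arcs avoid $S_0$. Hence the sector is a chart.

On an overlap, the supremum in (b) is bounded by a constant times
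\[
n|t|^\rho e^{-cn|t|^\rho},\qquad n|t|^{cn},\qquad ne^{-cn}|t|^\epsilon
\]
in the three cases, with $c>0$. Each of these has the stated properties.
\end{proof}

Take two charts, and label their sheets alike on a component of the intersection. Write $v_i'=\sum_jc_{ij}v_j$. If $c_{ij}\ne0$ then $u_j\le u_i$ on the component. By the maximum principle,
\begin{equation}\label{triangular}
v_i'=c_{ii}v_i+\sum_{j:\,u_j<u_i}c_{ij}v_j ,
\end{equation}
where the inequalities hold on the whole component. This matrix is triangular. So the constants $c_{ii}$ are non-zero and form a cocycle. They define a flat line bundle $\cL$ on the connected surface $\cR^\circ=\cR\setminus z^{-1}(T\cup\{\infty\})$.

\section{Strong asymptotics}\label{strong}

\subsection{A growth estimate}
The following lemma uses the frequency function method of Agmon and Nirenberg \cite{AN}. Norms of functions of $\theta$ are $L^2$ norms on the circle.

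\begin{lemma}\label{growth}
Let $\Phi:[0,\infty)\times\R/2\pi\mathbb Z\to\C^r$ be smooth, with $\|\Phi(s)\|\ne0$ for all $s$, and suppose that
\[
\partial_s\Phi=\bigl(-\ii\partial_\theta+L(s,\theta)\bigr)\Phi
\]
for a smooth matrix $L$. Put $\beta(s)=\sup_\theta|\partial_sL|$. Assume that $|L|$, $\beta$ and $\int_0^\infty\beta$ are at most $K$, and that $\|\Phi(s)\|=O(e^{Ks})$. Then
\[
\|\Phi(s)\|\le Ce^{Ns}\|\Phi(0)\|,
\]
where $C$ and $N$ depend only on $K$ and $r$.
\end{lemma}

\begin{proof}
Put $\epsilon=1/(4r)$ and fix $s_*$. By Floquet's theorem, a periodic matrix $U(\theta)$ conjugates $-\ii\partial_\theta+L(s_*,\cdot)$ to $-\ii\partial_\theta+\Lambda$ with $\Lambda$ constant. We define the logarithm of the monodromy with a cut at angular distance at least $\pi/r$ from its eigenvalues. Then $\Lambda$ and $U^{\pm1}$ are bounded in terms of $K$ and $r$. After triangularizing $\Lambda$ and rescaling the basis, we may assume that $\Lambda$ is within $\epsilon/2$ of a diagonal matrix $\Lambda_0$, and that $|U^{\pm1}|\le C_1=C_1(K,r)$.

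Let $\eta=\epsilon/(2C_1^2)$. On an interval that contains $s_*$ and on which $\int\beta\le\eta$, the function $\phi=U^{-1}\Phi$ satisfies
\[
\phi'=(H+\ii\Im\Lambda_0+\mathcal E)\phi,\qquad H=-\ii\partial_\theta+\Re\Lambda_0,\qquad\|\mathcal E\|\le\epsilon.
\]
Put $\nu=\langle H\phi,\phi\rangle/\|\phi\|^2$ and $\sigma=\|(H-\nu)\phi\|/\|\phi\|$. Since $H$ is self-adjoint and commutes with $\Im\Lambda_0$, differentiation gives
\begin{equation}\label{frequency}
\bigl|(\log\|\phi\|)'-\nu\bigr|\le\epsilon,\qquad\nu'\ge2\sigma(\sigma-\epsilon).
\end{equation}
Now $\sigma$ is at least the distance from $\nu$ to the spectrum of $H$, which is a union of $r$ translates of $\mathbb Z$. On some other translate of $\mathbb Z$ this distance is at least $2\epsilon$, and $\nu$ cannot cross those levels downwards. Hence, within the interval,
\begin{equation}\label{monotone}
\nu(s')\ge\nu(s)-1\qquad\text{for }s'\ge s.
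\end{equation}

Choose $0=s_0<s_1<\dots<s_J=\infty$ so that $\int\beta$ equals $\eta/2$ on each finite piece and is at most $\eta/2$ on the last. Then $J\le2K/\eta+1$, and every piece has length at least $\ell=\eta/(2K)$. Let $\phi_j,\nu_j$ be the functions above for the interval $[s_{j-1},s_j+\ell]$.

By \eqref{frequency}, \eqref{monotone} and the growth assumption, $\nu_J\le K+2$. Suppose that $\nu_{j+1}\le N_{j+1}$ on $[s_j,s_{j+1}]$. The norms of $\phi_j$ and $\phi_{j+1}$ agree up to a factor $C_1^2$. Comparing their growth on $[s_j,s_j+\ell]$, we find a point of that interval where $\nu_j\le N_{j+1}+2\epsilon+4\ell^{-1}\log C_1$. By \eqref{monotone}, the same bound plus one holds on $[s_{j-1},s_j]$.

So all $\nu_j$ are bounded above on their pieces in terms of $K$ and $r$. It remains to integrate \eqref{frequency} over at most $J$ pieces.
\end{proof}

\subsection{The main theorem}
Fix a finite atlas of $\C\setminus T$, made of the sectors of Proposition \ref{charts}(b) and some discs. Nuttall's \emph{scalar problem} of order $n$ takes the following form. We ask for holomorphic functions $B_0,\dots,B_m$ in each chart such that
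\begin{equation}\label{scalar}
B_i'=c_{ii}B_i\ \text{ on overlaps},\qquad B_i=O\bigl(|t|^{-N}e^{nu_i}\bigr)\ \text{ in the sectors}.
\end{equation}
Here the prime refers to the second chart, as in \eqref{triangular}. Thus $B$ is one function on $\cR^\circ$ with constant multipliers and prescribed growth at the punctures.

\begin{theorem}\label{main}
Consider any sequence of type II polynomials for exponential weights, or of type I polynomials for a Fuchsian system. There is a number $N$ such that, after the polynomials are multiplied by suitable constants, there are solutions $B_n$ of \eqref{scalar} with
\begin{equation}\label{asymptotics}
y_n(v_i)=B_{n,i}+o(e^{nu_i}),\qquad i=0,\dots,m,
\end{equation}
locally uniformly in every chart as $n\to\infty$.

The functions $\Psi_{n,i}=e^{-nG_i}B_{n,i}$ are locally bounded, and none of their subsequential limits vanishes identically. The dimension of the solution space of \eqref{scalar}, and the number of zeros of $B_n$ on $\cR^\circ$, are bounded independently of $n$.

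The same holds for the two dual problems, with $v_i$, $G_i$, $c_{ii}$ replaced by $v_i^*$, $-G_i$, $c_{ii}^{-1}$.
\end{theorem}

\begin{proof}
In each chart put $F_i=e^{-nG_i}y_n(v_i)$. By \eqref{triangular},
\begin{equation}\label{jump}
F_i'=e^{n(G_i-G_i')}\Bigl(c_{ii}F_i+\sum_{j:\,u_j<u_i}c_{ij}e^{-n(G_i-G_j)}F_j\Bigr).
\end{equation}
The first factor is a constant of modulus one. So the norms $|F|$ in different charts are comparable, uniformly in $n$. Let the sectors have radius $2r_0$, and let $X$ be the compact set obtained by removing the discs $|t|<r_0/2$. We normalize the polynomials so that $\sup_X|F|=1$.

\emph{Step 1: a bound for each fixed $n$.} At a finite point of $T$ we have $F=O(|t|^{-N_0})$ by \eqref{apriori}, where we take $N_0\geq0$. At infinity write $v_i=\sum_ja_{ij}b_j^\pm$. If $a_{ij}\ne0$, then $\varphi_j\le u_i+C$ by \eqref{exchange} and Theorem \ref{surface}(c). So again $F=O(|t|^{-N_0})$. The constants depend on $n$, but the exponent does not.

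\emph{Step 2: a uniform bound.} Write $t=r_0e^{-s-\ii\theta}$. On the overlap of two sectors, \eqref{jump} reads $F'=Y\Delta(I+\mathsf N)F$. Here $Y$ is a constant unitary matrix, which includes any relabelling of the sheets, $\Delta=\operatorname{diag}(c_{ii})$, and $\mathsf N$ is holomorphic, bounded and nilpotent.

Choose a skew-Hermitian $\log Y$ of norm at most $\pi$. Let $\chi(\theta)$ increase smoothly from $0$ to $1$ inside the overlap. Define
\[
\Phi=\mathsf KF,\qquad \mathsf K=e^{\chi\log Y}e^{\chi\log\Delta}(I+\chi\mathsf N)
\]
on the overlaps, and $\Phi=F$ elsewhere. Then $\Phi$ is smooth and single-valued, and $|\Phi|$ is comparable to $|F|$. It does not vanish on a whole circle, because $y_n\ne0$.

Since $F$ and $\mathsf N$ are holomorphic in $s+\ii\theta$, the function $\Phi$ satisfies the equation of Lemma \ref{growth} with
\[
L=\ii\,\frac{d\chi}{d\theta}\,(\partial_\chi\mathsf K)\,\mathsf K^{-1}.
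\]
This matrix is uniformly bounded, and $|\partial_sL|\le C|\partial_s\mathsf N|$. By Proposition \ref{charts}(b) and Step 1, the hypotheses of the lemma hold with $K$ independent of $n$. The lemma and Cauchy's estimates give
\begin{equation}\label{tame}
|F|\le C|t|^{-N},\qquad 0<|t|\le r_0/2,
\end{equation}
with $C$ and $N$ independent of $n$.

\emph{Step 3: limits.} By \eqref{tame}, the functions $F$ form a normal family in every chart. Pass to a subsequence along which $F\to\Psi$ and the constants $e^{n(G_i-G_i')}$ converge to a unitary cocycle $\varpi$. The sum in \eqref{jump} tends to zero. So $\Psi$ is a holomorphic section of $\cL\otimes\varpi$ on $\cR^\circ$, and it satisfies \eqref{tame}. It is not zero, because $\sup_X|F|=1$. Since $\cR^\circ$ is connected, it vanishes identically on no sheet.

\emph{Step 4: the functions $B_n$.} The residues of $dG$ are integers, so all the cocycles $\varpi$ are trivial around the punctures. Let $H_\varpi$ be the space of sections of $\cL\otimes\varpi$ that are $O(|t|^{-N})$. Near a puncture, such a section is a fixed complex power of the local coordinate times a holomorphic function. So $H_\varpi$ is the space of holomorphic sections of a line bundle on $\cR$, whose degree does not depend on $\varpi$. This degree bounds the number of zeros.

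We increase $N$ until the degree exceeds $2g-2$, where $g$ is the genus. The first cohomology then vanishes, so the spaces $H_\varpi$ have constant dimension and depend continuously on $\varpi$. For $\varpi=(e^{n(G_i-G_i')})$, multiplication by $e^{nG}$ identifies $H_\varpi$ with the solution space of \eqref{scalar}.

Let $\Psi_n$ be an element of this $H_\varpi$ closest to $F$ on a fixed closed disc in one chart. Along any subsequence as in Step 3, the distance tends to zero by continuity. Every limit of $\Psi_n$ then agrees with $\Psi$ on the disc, and hence everywhere. So $F-\Psi_n\to0$ locally uniformly along the full sequence, which is \eqref{asymptotics}.

For the dual problems, the dual bases satisfy \eqref{triangular} with $-u$ in place of $u$. If $b_j^{\pm*}$ occurs in $v_i^*$, then $v_i$ occurs in $b_j^\pm$, so that $-\varphi_j\le-u_i+C$. This gives Step 1, and the other steps are unchanged.
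\end{proof}

\begin{remark}
The polynomials are recovered from
\[
z^pP=y_n(b_0),\qquad A_kw_k=y_n(b_k^{\pm*}),\qquad \mathbf A=\sum_iy_n(v_i)v_i^*,\qquad\mathbf P=\sum_iy_n(v_i^*)v_i.
\]
Expanding $b_0$ and $b_k^{\pm*}$ in the chart bases gives \eqref{form}. Outside $S$ one term dominates. So $\frac1n\log|y_n(v)|\to\psi(v)$ in measure, and $\psi$ is unique up to a constant. By Hurwitz's theorem, each polynomial has a bounded number of zeros in any compact subset of $\C\setminus(S\cup T)$.
\end{remark}

\begin{remark}
In the Fuchsian case, order the branches as $u_0\le u_1\le\cdots$, and consider the unbounded component of $\{z\notin T:u_0<u_1\}$. There $v_0$ is a multiple of $f$, so the last formula gives
\[
P_k/P_0-f_k/f_0=O\bigl(e^{-n(u_1-u_0)}\bigr).
\]
This is uniform on compact subsets, outside discs of any fixed radius around the zeros of $f_0$ and around the boundedly many zeros of $B_n$.
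\end{remark}

\section{Theta functions and the external source model}\label{theta}

\subsection{Regular spectral curves}
We now consider type II polynomials with $\Sigma=\R$ and $\vec n=n\vec d$, and type I polynomials for a system in which $\mathcal A\,dz$ has only simple poles on $\overline\C$. Let $\infty_0$ be the point over infinity near which $u=\kappa_0\log|z|+O(1)$. At $q\in\cR$ let $e_q$ be the ramification index, and $\tau$ a local coordinate with $\tau^{e_q}=t$. We call $\cR$ \emph{regular} if the following conditions hold.
\begin{itemize}
\item[(i)] Over $\C\setminus E$, the map $(z,\xi,u)$ is injective, and $d\xi\ne0$ at the ramification points.
\item[(ii)] In the Fuchsian case, $u$ separates the points over each point of $E$, and $dG\ne0$ at those that are ramified. The same holds over infinity for $G-\log z$, with $\infty_0$ left out.
\end{itemize}
Condition (i) allows square root edges and Pearcey points. It also allows double points of the plane curve $(z,\xi)$ at which the two values of $u$ differ.

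Under (ii), the sublevel sets of $\psi$ near $z_0\in E\cup\{\infty\}$ give a flag of local subsystems, with one quotient of rank $e_q$ for each $q$ over $z_0$. Since the singularity is regular, these subsystems span holomorphic subbundles near $z_0$. A holomorphic change of frame therefore makes the system block triangular, still with a simple pole. Let $\sigma_q$ be the trace of the residue of the diagonal block of $q$, in the coordinate $t$. We put
\[
\nu_q=\sigma_q\ \text{ over }E,\qquad\nu_q=\sigma_q-e_q\ \text{ over }\infty\ (q\neq\infty_0),\qquad\nu_{\infty_0}=m-1.
\]
For exponential weights we put $\nu_{\infty_0}=-1$. All other $\nu_q$ are zero. In the Fuchsian case $\sigma_{\infty_0}=0$ and the traces add up to zero. So $\sum\nu_q=-1$ in both cases.

Let $\omega$ be the vector of normalized holomorphic differentials, $\mathsf E$ the prime form, and $\theta[\delta]$ the theta function with characteristic $\delta\in\C^{2g}$, see \cite{Fay}. Define
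\begin{equation}\label{Theta}
\Theta_n(q)=\frac{e^{nG(q)}}{\sqrt{dz(q)}}\;\theta[\delta_n]\Bigl(\int_{\infty_0}^q\omega\Bigr)\prod_{q'}\mathsf E(q,q')^{\nu_{q'}} .
\end{equation}
Since $\sum\nu_q=-1$, this is a function with constant multipliers. We choose $\delta_n$ so that its multipliers along a canonical homology basis are those of $\cL$. The periods of $dG$ are imaginary, so we can take $\delta_n=\delta_0+\{n\delta_1\}$ with $\delta_1$ real, where the braces denote fractional parts. For $g=0$ the theta factor is $1$.

\begin{theorem}\label{explicit}
Let $\cR$ be regular. Let $n\to\infty$ along a sequence such that, for no limit point $\delta$ of $\delta_n$, the function $\theta[\delta](\int_{\infty_0}^q\omega)$ vanishes identically in $q$. Then \eqref{asymptotics} holds with $B_n=C_n\Theta_n$ for suitable constants $C_n$.
\end{theorem}

\begin{proof}
Let $\Psi$ be a limit as in Step 3 above. By \eqref{tame}, near each $q$ it is $\tau^\beta$ times a non-vanishing holomorphic function, for some $\beta\in\C$. We claim that
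\begin{equation}\label{order}
\Psi\sqrt{dz/d\tau}=\tau^{\nu_q}\times\text{holomorphic}.
\end{equation}
Granting this, $\cL$ and $\Theta_n$ have the same multipliers around the punctures too. Moreover $\Psi\sqrt{dz}\prod\mathsf E^{-\nu_{q'}}$ is a holomorphic section of the line bundle of degree $g$ to which $\theta[\delta](\int^q\omega)$ belongs. By Riemann's theorem \cite{Fay}, that theta function spans the space of sections unless it vanishes identically. The theorem then follows by continuity in $\delta$. We prove \eqref{order} in three cases, writing $e=e_q$.

\emph{Points over $\C\setminus E$.} By (i), the sheets through $q$ form one group in Proposition \ref{charts}(a). We use charts compatible with that splitting, obtained by applying Proposition \ref{charts}(a) to each summand. Let ${\rm Wr}_n$ be the Wronskian of the functions $y_n(v)$, where $v$ runs through a fixed basis of the summand of $q$. Let $H$ be holomorphic, with $\Re H$ the sum of the $e$ branches of $u$ at $q$. The functions
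\[
n^{-e(e-1)/2}e^{-nH}\,{\rm Wr}_n
\]
are holomorphic near $t=0$ and bounded on a small circle. So along a subsequence they have a holomorphic limit.

In a chart we have $y_n(v_i)=e^{nG_i}F_i$, so this limit is a non-zero constant times
\begin{equation}\label{vandermonde}
\prod_i\Psi_i\prod_{i<k}(\xi_k-\xi_i),
\end{equation}
with indices running over the $e$ sheets. By (i), this product is asymptotic to a constant times $t^{\beta+(e-1)/2}$. Hence $\beta+(e-1)/2$ is a non-negative integer, which is \eqref{order}.

\emph{Points over $E\cup\{\infty\}$ in the Fuchsian case.} Let $q$ lie over $E$, and use the block triangular frame. For $v$ in the step of the flag that belongs to $q$, we have
\[
y_n(v)=\mathbf A^q\cdot v^q+\text{terms from the lower blocks}.
\]
Here $\mathbf A^q$ is holomorphic and $v^q$ solves the diagonal block. The lower components of $\mathbf A$ are combinations of the $y_n(w)$ with $w$ in the lower steps of the flag. By (ii), they are exponentially negligible near a small circle.

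Let ${\rm Wr}_n$ be the Wronskian of the $e$ functions $\mathbf A^q\cdot v^q$. The block has a simple pole, so ${\rm Wr}_n$ is $t^{\sigma_q-e(e-1)/2}$ times a holomorphic function. As before, this property passes to \eqref{vandermonde}. By (ii), that product is now asymptotic to a constant times $t^{\beta-(e-1)^2/2}$. So $\beta+(e-1)/2-\sigma_q$ is a non-negative integer, as required.

Over infinity the same argument applies to $t^n\mathbf A$ and $G-\log z$ in the coordinate $t$. The relation $dz=-dt/t^2$ accounts for the shift by $e_q$. At $\infty_0$, the function $e^{-nG_0}\mathbf A\cdot f$ is holomorphic and $O(z^{-m})$, and so is its limit.

\emph{Points over infinity for exponential weights.} In a sector where the $\varphi_i$ drift apart, Theorem \ref{surface} labels the branches so that $\psi(b_i^\pm)=u_i$ and $G_i=V_i+\kappa_i\log z+O(1)$. The differences of the $V_i$ are non-constant, so $\cR$ is unramified over infinity. The exceptional directions are finite in number and not real. Lemma \ref{path}, applied to short arcs across them, shows that the bases $b^\pm$ define charts around $\Omega^\pm$ when $R$ is large.

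In these charts $F_0=e^{-nG_0}P$ is holomorphic at infinity, and so is its limit. For $k\ge1$ the function $F_k$ is $O(1/z)$. Its jump on the real line is $F_0e^{n(G_0-G_k)}=O(e^{-cn|x|})$. By Cauchy's formula, the limit $\Psi_k$ is holomorphic at infinity and vanishes there. Since $\sqrt{dz}$ has simple poles over infinity, this is \eqref{order}.
\end{proof}

\subsection{The external source model}
For the ensemble \eqref{model}, the condition on $\delta_n$ always holds. We fix the additive constant in $u$ by requiring $u-|\vec d|\log|z|\to0$ at $\infty_0$.

\begin{theorem}\label{source}
Let $V$ be a real polynomial of positive even degree with positive leading coefficient. Let $A$ have distinct eigenvalues $a_1,\dots,a_m$ with multiplicities $nd_1,\dots,nd_m$, and let $P$ be the average characteristic polynomial of \eqref{model}.

The zeros of $P$ are real and uniformly bounded. If $\cR$ is regular, then $\theta[\delta_n](0)$ is bounded away from zero for large $n$. In every chart, with $b_0=\sum c_iv_i$, we then have
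\[
P(z)=\sum_{i=0}^mc_i\bigl(C_n\Theta_{n,i}(z)+o(e^{nu_i(z)})\bigr)
\]
locally uniformly as $n\to\infty$. The constant $C_n$ is fixed by $C_n\Theta_n\sim z^{|\vec n|}$ at $\infty_0$.
\end{theorem}

\begin{proof}
Here $V_k=V-a_kx$. We allow $\vec n=n\vec d+j\vec e_1$ with $j\ge0$ fixed, and put $l=|\vec n|$. The $l$ functions $x^iw_k$, $i<n_k$, form a Chebyshev system. So $P$ has $l$ simple real zeros, see \cite{NS}.

Let $x_*$ be one of them, and put $\tilde P=P/(x-x_*)$. Form the determinant of the $l$ functions at $x$ and at the other $l-1$ zeros. By the confluent Harish-Chandra--Itzykson--Zuber formula, it is a non-zero constant times $\tilde Phe^{-nV}$, where
\[
h(x)=\int e^{n\Tr(AUXU^*)}\,dU
\]
and $X$ is the diagonal matrix of these $l$ points. Thus $h>0$ and $|h'/h|\le n\max|a_k|$.

The determinant is orthogonal to $P$. So $x_*$ is the mean of the probability density proportional to $\tilde P^2he^{-nV}$. We have $\tilde P(x)^2\le(C+C|x|)^{2l}\int_{-1}^1\tilde P^2$. Hence the density is at most $e^{n(C+C|x|-V(x))}$, and $x_*$ is bounded.

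Now let $\cR$ be regular, and take a subsequence with $\delta_n\to\delta$. Let $\cN$ be the line bundle of degree $g-1$ of half-differentials with characteristic $\delta$. For each $j$, the proof of Theorem \ref{explicit} gives a limit $\Psi\sqrt{dz}$ that is a section of $\cN$, holomorphic except for a pole of order at most $j+1$ at $\infty_0$. The functions $z^{-j}F_0$ have no zeros in a fixed neighborhood of infinity, the point $\infty$ included. By Hurwitz's theorem the pole has order exactly $j+1$. It follows that
\[
h^0\bigl(\cN(j\infty_0)\bigr)\ge h^0(\cN)+j\qquad\text{for all }j.
\]
For large $j$, the left-hand side equals $j$ by the Riemann--Roch theorem. So $h^0(\cN)=0$, which means that $\theta[\delta](0)\ne0$.

Theorem \ref{explicit} therefore applies to the full sequence. For $j=0$ we have also seen that $F_0(\infty)$ stays away from zero, so the monic normalization is allowed.
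\end{proof}

\begin{remark}
For $V(x)=x^2/2$, the saddle points $s$ of the integral in \cite{BK} satisfy $z=s+\sum d_k/(s-a_k)$, and $\xi=z-s$. On this curve of genus zero, \eqref{Theta} is a constant times $e^{nG}\sqrt{ds/dz}$, which is the usual contribution of a saddle point.
\end{remark}

\end{document}
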